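\documentclass[12pt]{amsart}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\RR}{\mathrm{R}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\lcm}{\mathrm{lcm}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\pD}{{}^{p}D}

\title{Degrees of subvarieties of very general hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\PP^{n+1}$ be a very general complex hypersurface of large degree $d$. We prove that $d$ divides $\lcm(1,\dots,n)\cdot\deg Z$ for every subvariety $Z\subset X$ of positive dimension. This proves the Griffiths--Harris conjecture in every dimension for all large degrees prime to $n!$. It follows that for $n\geq3$ the integral Hodge conjecture fails for $X$ in every large degree, including the prime degrees left open in \cite{Pau}.
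\end{abstract}

\maketitle

\section{Introduction}
All varieties are defined over $\CC$.

\subsection{Main result}
Let $X\subset\PP^{n+1}$ be a very general hypersurface of degree $d$. For $n=3$ and $d\geq6$, Griffiths and Harris \cite{GH} conjectured that $d$ divides the degree of every curve on $X$. For any $n$ and $d\geq2n$, the same is expected of every subvariety of positive dimension \cite[Conjecture 2]{Pau}. Put $d_0(n)=(5n)^{(n+1)(n+2)}$.

\begin{theorem}\label{main}
Let $d\geq d_0(n)$. If $Z\subset X$ is a closed subvariety of dimension $r\geq1$, and $s=n+1-r$, then
$$d\ \big|\ \lcm(1,\dots,s)\cdot\deg Z.$$
\end{theorem}

For $n/2<c<n$, the group $\HH^{2c}(X,\ZZ)\cong\ZZ$ is generated by a Hodge class of degree $1$. As $d_0(n)>n!$, we obtain:

\begin{corollary}\label{cor}
Let $n\geq3$ and $d\geq d_0(n)$.
\begin{enumerate}
\item If $d$ is prime to $n!$, then $d$ divides the degree of every subvariety of $X$ of positive dimension.
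\item The integral Hodge conjecture fails for $X$ in every codimension $c$ with $n/2<c<n$.
\end{enumerate}
\end{corollary}

Building on work of Koll\'ar, Paulsen \cite{Pau} proved (1) for a set of degrees of positive density and (2) for a set of density one. Neither set contains a prime. We do not obtain the Griffiths--Harris conjecture in full: the factor $\lcm(1,\dots,s)$ remains, as do the degrees below $d_0(n)$.

\subsection{Sketch of the proof}
First we construct a degeneration of $X$ with $s$ parameters, in which the hyperplane $x_j=0$ splits off when the $j$-th parameter vanishes. On a model of the ambient space we find a cohomology class that is killed by the class of the hypersurface. Its coefficients are integers, except for one, which equals $\lcm(1,\dots,s)/d$.

Next we show that this class vanishes on the family of limits of $Z$. This uses a version with supports of Nori's connectivity theorem \cite{Nor}, applied to the deepest stratum of each degenerate fiber.

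The main difficulty is that $Z$ is defined only over an unknown cover of the base, where integral classes can become divisible. We therefore let each parameter be a vector in $\CC^N$. Artin's vanishing theorem then allows us to discard the contribution of the boundary after restricting to general linear subspaces. These arguments are postponed to Section \ref{finish}.

What remains is a divisibility for the generator of $\HH^s_c(\mathbb{G}_m^s,\ZZ)$ on a cover of the torus. By Artin's theorem again, this generator keeps its order modulo any integer on every cover, and the theorem follows.

\section{Preparation}
Varieties may be reducible. Sheaves are algebraically constructible sheaves in the complex topology, and tensor products are derived.

\subsection{Artin's vanishing theorem}
Take coefficients in $\QQ$ or $\ZZ/M$. A complex $K$ on $Y$ lies in $\pD^{\geq k}$ if $i_\sigma^!K\in D^{\geq k-\dim\sigma}$ for every stratum $\sigma$ of an adapted stratification. This implies $K\in D^{\geq k-\dim Y}$. We use the following facts \cite[\S2 and \S4.1]{BBD}.
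\begin{itemize}
\item[(P1)] For an immersion $\iota$, the functors $\iota^!$ and $\RR\iota_*$ preserve $\pD^{\geq k}$. If $\iota$ is affine, $\RR\iota_*$ preserves perverse sheaves.
\item[(P2)] Restriction to the common zeros of $c$ regular functions sends $\pD^{\geq k}$ into $\pD^{\geq k-c}$.
\item[(P3)] If $Y$ is affine and $K\in\pD^{\geq k}$, then $\HH^i_c(Y,K)=0$ for $i<k$.
\end{itemize}

\begin{lemma}\label{torus}
Let $f\colon Y\to\mathbb{G}_m^s$ be proper and surjective. Then the pullback $\HH^s_c(\mathbb{G}_m^s,\ZZ/M)\to\HH^s_c(Y,\ZZ/M)$ is injective.
\end{lemma}
\begin{proof}
Replacing $Y$ by a closed subvariety, we may assume that $f$ is finite \'etale over a dense affine open subset $\iota\colon U\to\mathbb{G}_m^s$. Consider the maps
$$\ZZ/M[s]\to\RR f_*\ZZ/M[s]\to P:=\RR\iota_*\iota^*\RR f_*\ZZ/M[s].$$
By (P1), $P$ is perverse. The composite is injective over $U$, and $\ZZ/M[s]$ has no nonzero perverse subobject supported outside $U$. So the composite is injective as a map of perverse sheaves. Its cokernel has $\HH^{-1}_c=0$ by (P3), hence the composite is injective on $\HH^0_c$.
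\end{proof}

\subsection{Nori's connectivity theorem}\label{nori-section}
Let $H=\PP^{m+1}$ with $m\geq0$, and let $\mathbb{S}$ be the vector space of forms of degree $e$ on $H$. The universal hypersurface $W\subset H\times\mathbb{S}$ is smooth. With $\pi$ denoting the projections to $\mathbb{S}$, define $V\in D^{\leq2m+2}(\mathbb{S})$ by the Gysin triangle
$$V\to\RR\pi_*\QQ_W\to\RR\pi_*\QQ_{H\times\mathbb{S}}[2].$$

\begin{proposition}\label{nori}
Let $S\to\mathbb{S}$ be a smooth morphism, and let $Y\subset S$ be a smooth closed subvariety of pure codimension $c$. If $e\geq3m+2c$, then
$$\Hom(V|_Y,\QQ_Y[-k])=0\qquad\text{for all }k\geq2.$$
\end{proposition}

For $c=0$ this is contained in Nori's theorem. Versions for families of smooth hypersurfaces of bounded corank are in \cite{Voi,Otw}. We need to allow singular hypersurfaces, so we run the argument of Nori and Paranjape \cite{Nor,Par} with supports.

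\begin{proof}
Write $H_S=H\times S$ and $W_S=W\times_{\mathbb{S}}S$. Both are smooth, so the Gysin map is dual to restriction. Together with purity for $Y\subset S$, this identifies our group with
$$\HH^i_Y(H_S,W_S;\QQ),\qquad i=2m+2c+1-k\leq2m+2c-1,$$
where the supports are in the preimage of $Y$.

Put $\Omega^p_{\mathrm{rel}}=\ker(\Omega^p_{H_S}\to\Omega^p_{W_S})=\Omega^p_{H_S}(\log W_S)(-W_S)$. We claim that for $p\leq2m+2c-1$, the complex $\RR\pi_*\Omega^p_{\mathrm{rel}}$ is a vector bundle placed in degree $m+1$.

Fix a point $u\in S$ with image $F\in\mathbb{S}$, and let $\Theta$ be the restriction of the logarithmic tangent bundle $T_{H_S}(-\log W_S)$ to $H\times\{u\}$. It is the kernel of
$$\mathcal{O}(1)^{m+2}\oplus(T_uS\otimes\mathcal{O})\to\mathcal{O}(e),$$
given by the partial derivatives of $F$ and the surjection $T_uS\to\mathbb{S}$. Hence $\Theta$ is an extension of $\mathcal{O}(1)^{m+2}$ by the sum of a trivial bundle and $\ker(\mathbb{S}\otimes\mathcal{O}\to\mathcal{O}(e))$. These bundles are $1$-regular, so $\wedge^p\Theta$ is $p$-regular \cite[\S1.8]{Laz}. Since $e-m-2\geq p-1$, the bundle $\wedge^p\Theta(e-m-2)$ has no higher cohomology. Serre duality and base change give the claim.

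Local cohomology of a vector bundle along $Y$ vanishes in degrees less than $c$. Therefore
\begin{equation}\label{coherent}
\HH^q_Y(H_S,\Omega^p_{\mathrm{rel}})=0\qquad\text{for }q\leq m+c,\quad p\leq2m+2c-1.
\end{equation}

The mixed Hodge structure $\HH^i_Y(H_S,W_S;\QQ)$ sits between $\HH^{i-1}_Y(W_S)$ and $\HH^i_Y(H_S)$, so its weights are at least $i-1$. It therefore vanishes if $F^{p_0}=0$ for $p_0=\lceil(i-1)/2\rceil$. The Hodge filtration is computed by logarithmic de Rham complexes on compatible compactifications of $H_S$, of $W_S$, and of their open parts over $S\setminus Y$ \cite{Del}. These map to the algebraic de Rham complexes, respecting the filtration by degree. Thus $F^{p_0}$ lies in the image of $\mathbb{H}^i_Y(H_S,\Omega_{\mathrm{rel}}^{\geq p_0})$. This group vanishes by \eqref{coherent}, because $i-p_0\leq m+c$.
\end{proof}

\subsection{Admissible complexes}
Call a complex of $\QQ$-sheaves on $Y$ \emph{admissible} if it is obtained by finitely many extensions and direct summands from complexes $\RR g_*\QQ_{Y'}[-k]$, where $k\geq0$ and $g\colon Y'\to Y$ is a morphism of varieties.

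\begin{lemma}\label{admissible}
The class of admissible complexes is unchanged if we require $Y'$ to be smooth. It is stable under pullback and derived direct image. It contains every sheaf with finite monodromy along the strata of some stratification.
\end{lemma}
\begin{proof}
Let $\nu\colon Y''\to Y'$ be a resolution that is an isomorphism outside a nowhere dense closed subset $\Sigma$. Then $\QQ_{Y'}$ is an extension of $\RR\nu_*\QQ_{Y''}\oplus\QQ_\Sigma$ by $\RR\nu_*\QQ_{\nu^{-1}\Sigma}[-1]$. The first assertion follows by induction on dimension.

Stability under direct image is clear. For smooth $Y'$, choose a compactification $\iota\colon Y'\to\overline{Y'}$ over $Y$ with simple normal crossing boundary. The cohomology sheaves of $\RR\iota_*\QQ$ are sums of constant sheaves on closed subvarieties. So we may instead require $g$ to be proper, and stability under pullback follows by base change.

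Finally, the extension by zero of a local system with finite monodromy on a stratum is a summand of $g_!\QQ$, for $g$ a finite \'etale cover of the stratum. If $\bar g$ is a compactification of $g$ with boundary $\partial$, then $g_!\QQ$ is an extension of $\RR\bar g_*\QQ$ by $\RR\bar g_*\QQ_\partial[-1]$.
\end{proof}

\begin{corollary}\label{nori-cor}
Let $U$ and $A$ be smooth irreducible varieties, let $\varphi\colon U\times A\to\mathbb{S}$ be smooth, and let $K$ be admissible on $U\times A$. Suppose that $e\geq3m+2\dim U$. After replacing $A$ by any sufficiently small dense open subset, $\Hom(\varphi^*V,K[-k])=0$ for all $k\geq2$.
\end{corollary}
\begin{proof}
We may assume that $K=\RR g_*\QQ_Y$ with $Y$ smooth. Shrink $A$ so that $Y\to A$ is smooth. The graph of $Y\to U$ embeds $Y$ in $S=U\times Y$ with codimension $\dim U$, and $S\to U\times A\to\mathbb{S}$ is smooth. Now use adjunction and Proposition \ref{nori}.
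\end{proof}

\subsection{The degeneration}
From now on $n,d,r,s$ are as in Theorem \ref{main}. Put
$$N=(5n)^{(s+1)^2+s},\qquad\text{so that}\qquad d\geq3n+2sN.$$
Let $T=(\CC^N)^s$, with points $t=(t_1,\dots,t_s)$. For $J\subset I=\{1,\dots,s\}$ put
$$T_J=\{t_j=0\text{ for }j\in J\},\qquad U_J=\{t_j=0\iff j\in J\}.$$
Put also $x_J=\prod_{j\in J}x_j$ and $H_J=\{x_j=0\text{ for }j\in J\}\subset\PP^{n+1}$. Note that $H_I\cong\PP^r$.

A \emph{slice of size $N'$} is a product $T'\subset T$ of $s$ linear subspaces of dimension $N'$. We write $T'_J=T'\cap T_J$ and $U'_J=T'\cap U_J$.

Let $A$ be the vector space of tuples $(G_J)_{J\subset I}$, where $G_J$ is a multilinear function of $(t_j)_{j\notin J}$ with values in the forms of degree $d-|J|$ on $\PP^{n+1}$. Consider
$$F=\sum_{J\subset I}x_J\,G_J(t).$$
Over $T_J$ the form $F$ is divisible by $x_J$. Let $\mathbb{S}_J$ be the space of forms of degree $d-|J|$ on $H_J$, and define
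$$\varphi_J\colon U_J\times A\to\mathbb{S}_J,\qquad\varphi_J=(F/x_J)|_{H_J}.$$
For fixed $t\in U_J$ this map is linear and surjective. Hence its restriction to $U'_J\times A$ is smooth for every slice $T'$. Let $V_J$ be the pullback by $\varphi_J$ of the complex $V$ of Section \ref{nori-section}.

Let $\beta\colon\widetilde T=(\mathrm{Bl}_0\,\CC^N)^s\to T$ be the blow-up, with exceptional divisors $\Delta_j$. Let $\mathcal{P}$ be the fiber product of the $s$ blow-ups of $\PP^{n+1}\times\widetilde T\times A$ along the loci $\{x_j=0\}\cap\Delta_j$. Write $\pi\colon\mathcal{P}\to\widetilde T\times A$ for the projection, and $h$ for the pullback of the hyperplane class. Then
$$\pi^{-1}\Delta_j=E_j+D_j,$$
where $E_j$ is the exceptional divisor and $D_j$ is the strict transform. Near $D_j$, a local equation of $\Delta_j$ factors as $x_jz_j$, where $x_j$ defines $E_j$ and $z_j$ defines $D_j$. In particular $[E_j]|_{D_j}=h|_{D_j}$.

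The pullback of $F$ vanishes on every $E_j$. Dividing by their equations, we obtain a divisor $\mathcal{X}\subset\mathcal{P}$ with
$$[\mathcal{X}]=dh-\textstyle\sum_j[E_j].$$
Over $U_J\times A$, the intersection $\bigcap_{j\in J}(E_j\cap D_j)$ is $H_J\times\beta^{-1}(U_J)\times A$. The equation of $\mathcal{X}$ restricts there to $\varphi_J$, since each term of $F$ indexed by a set $J'\not\supset J$ acquires a factor $z_j$ with $j\in J$.

Define complexes on $\mathcal{P}$ by
$$\mathcal{K}_j=[\,\ZZ_{\mathcal{P}}\to\ZZ_{E_j}\oplus\ZZ_{D_j}\,]\quad\text{(in degrees $0,1$)},\qquad\mathcal{K}=\mathcal{K}_1\otimes\dots\otimes\mathcal{K}_s.$$
The complex $\mathcal{K}_j$ is $\ZZ$ away from $\pi^{-1}\Delta_j$, and its restriction to $\pi^{-1}\Delta_j$ is quasi-isomorphic to $\ZZ_{E_j\cap D_j}[-1]$. Therefore
\begin{equation}\label{stalk}
\mathcal{K}\simeq\ZZ_{H_J\times\beta^{-1}(U_J)\times A}[-|J|]\qquad\text{over }U_J\times A.
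\end{equation}

The class of $\mathcal{X}$, with supports in $\mathcal{X}$, is a map $\ZZ_{\mathcal{X}}\to\ZZ_{\mathcal{P}}[2]$. Tensoring it with $\mathcal{K}_\QQ$, we define $\mathcal{V}$ on $\widetilde T\times A$ by the triangle
\begin{equation}\label{gysin}
\mathcal{V}\to\RR\pi_*(\mathcal{K}_\QQ|_{\mathcal{X}})\to\RR\pi_*\mathcal{K}_\QQ[2].
\end{equation}
The class with supports of a section of a line bundle commutes with pullback. So \eqref{stalk} gives
\begin{equation}\label{Vface}
\mathcal{V}\simeq\beta^*V_J[-|J|]\qquad\text{over }U_J\times A.
\end{equation}

\subsection{The limits of $Z$}
Let $\delta=\deg Z$. As $X$ is very general, $Z$ belongs to an irreducible family that dominates $\mathbb{S}_\emptyset$. Pull this family back by $\varphi_\emptyset$, and take the closure of a dominant component in the relative Hilbert scheme of $\mathcal{X}$. We obtain a proper surjective morphism
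$$\tilde f\colon B\to\widetilde T\times A$$
and a flat family $\rho\colon\mathcal{Z}\to B$ of closed subschemes of the fibers of $\mathcal{X}$. These subschemes have dimension $r$, and $h^r$ has degree $\delta$ on them. Put $f=\beta\circ\tilde f$.

Let $\mathcal{C}$ be the complex on $B$ obtained by applying $\RR^{2r}\rho_*$ to each term of $\mathcal{K}|_{\mathcal{Z}}$. The higher direct images vanish above degree $2r$, so termwise truncation gives a morphism $\RR\rho_*(\mathcal{K}|_{\mathcal{Z}})\to\mathcal{C}[-2r]$. Composing with pullback along $\mathcal{Z}\to\mathcal{X}$, we get
\begin{equation}\label{cycle}
\RR\pi_*(\mathcal{K}|_{\mathcal{X}})\to\RR\tilde f_*\mathcal{C}[-2r].
\end{equation}

The stalk of $\mathcal{C}$ at $b$ is the direct sum, over the $r$-dimensional components $\Gamma$ of $\mathcal{Z}_b$, of the stalk of $\mathcal{K}$ at a general point of $\Gamma$. By \eqref{stalk}, over $U_J\times A$ the complex $\mathcal{C}$ has a single cohomology sheaf, in degree $|J|$. This sheaf has free stalks and finite monodromy along strata. Put $K=\RR f_*\mathcal{C}$, and write
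$$K|_{U_J\times A}=K_J[-|J|].$$
Then $K_J\otimes\QQ$ and all the $K_J\otimes\ZZ/M$ lie in $D^{\geq0}$, and $K_J\otimes\QQ$ is admissible by Lemma \ref{admissible}.

By a \emph{step} we mean the passage from a slice of size $N'$ to a general subslice of size $N'/5n$, together with a shrinking of $A$ to a dense open subset. When a point $a\in A$ has been fixed, only the slice changes.

\begin{proposition}\label{key}
\leavevmode
\begin{enumerate}
\item After $(s+1)^2$ steps starting from $T$, the morphism $\mathcal{V}\to\RR\tilde f_*\mathcal{C}_\QQ[-2r]$ given by \eqref{gysin} and \eqref{cycle} restricts to zero.
\item Let $T'$ be a slice of size $(5n)^s$, and fix $a\in A$ and $M\geq1$. Every class in $\HH^{s-1}_c((T'\setminus U'_\emptyset)\times\{a\},K\otimes\ZZ/M)$ restricts to zero after $s$ steps.
\end{enumerate}
\end{proposition}

The proof is given in Section \ref{finish}.

\section{Proof of Theorem \ref{main}}
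By Proposition \ref{key}(1), we can fix a slice $T'$ of size $(5n)^s$ and a point $a\in A$ such that $\mathcal{V}\to\RR\tilde f_*\mathcal{C}_\QQ[-2r]$ is zero over $T'\times\{a\}$. We drop $a$ from the notation, and let $\mathcal{P}'\subset\mathcal{P}$ be the preimage of $T'$. Restriction to $\mathcal{X}$ followed by \eqref{cycle} defines
$$\cl\colon\HH^{s+2r}_c(\mathcal{P}',\mathcal{K})\to\HH^s_c(T',K).$$
The composite of restriction to $\mathcal{X}$ and the Gysin map is multiplication by $[\mathcal{X}]$. So the triangle \eqref{gysin} shows that, with rational coefficients,
\begin{equation}\label{implication}
[\mathcal{X}]\cdot\lambda=0\quad\Longrightarrow\quad\cl(\lambda)=0.
\end{equation}

\subsection{Reduction to a congruence}
The sections $1$ of $\ZZ_{E_j}$ and $\ZZ_{D_j}$ define classes
$$u_j,\ v_j\in\HH^1_{\pi^{-1}\Delta_j}(\mathcal{P},\mathcal{K}_j).$$
Put $w_j=u_j+v_j$. For $J\subset I$, let $b_J$ be the ordered product whose $j$-th factor is $u_j$ for $j\in J$ and $w_j$ otherwise. It is supported over $t=0$, so it defines a class in $\HH^s_c(\mathcal{P}',\mathcal{K})$.

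\begin{lemma}\label{matrix}
We have $h^{r+1}b_I=0$, and for every $J\subset I$,
$$[\mathcal{X}]\cdot b_J=h\cdot\Big((d-|J|)\,b_J+\sum_{j\in J}b_{J\setminus\{j\}}\Big).$$
\end{lemma}
\begin{proof}
The class $b_I$ comes from $\bigcap_jE_j$, which maps to $H_I\cong\PP^r$. This gives the first assertion.

The class $[E_j]$ lifts to $\HH^2_{\pi^{-1}\Delta_j}(\mathcal{P},\ZZ)$. The product $[E_j]w_j$ is its image under two consecutive maps in the exact sequence
$$\HH^2_{\pi^{-1}\Delta_j}(\mathcal{P},\ZZ)\to\HH^2(E_j,\ZZ)\oplus\HH^2(D_j,\ZZ)\to\HH^3_{\pi^{-1}\Delta_j}(\mathcal{P},\mathcal{K}_j).$$
Hence $[E_j]w_j=0$. Since $[E_j]|_{D_j}=h|_{D_j}$, we also have $[E_j]v_j=hv_j$. Therefore $[E_j]u_j=h(u_j-w_j)$, and the formula follows from $[\mathcal{X}]=dh-\sum_j[E_j]$.
\end{proof}

Put $L=\lcm(1,\dots,s)$, and define
$$\lambda_0=\frac Ld,\qquad\lambda_k=(-1)^k\frac{L}{k\binom sk}\binom{d-1}{k-1}\quad(1\leq k\leq s).$$
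For $k\geq1$ these are integers, because
$$\frac1{k\binom sk}=\int_0^1x^{k-1}(1-x)^{s-k}\,dx=\sum_{i=0}^{s-k}\binom{s-k}{i}\frac{(-1)^i}{k+i}.$$
The identities $(d-k)\binom{d-1}{k-1}=k\binom{d-1}k$ and $(k+1)\binom s{k+1}=(s-k)\binom sk$ give
$$(d-k)\lambda_k+(s-k)\lambda_{k+1}=0\qquad(0\leq k<s).$$
By Lemma \ref{matrix}, the class $\lambda=\sum_J\lambda_{|J|}h^rb_J$ is therefore killed by $[\mathcal{X}]$.

Now \eqref{implication} shows that $L\,\cl(h^rb_\emptyset)+d\,\xi$ is torsion for some integral class $\xi$. Choose $M\geq1$ killing it. Then
\begin{equation}\label{congruence}
ML\,\cl(h^rb_\emptyset)=0\qquad\text{in }\HH^s_c(T',K\otimes\ZZ/Md).
\end{equation}

\subsection{Reduction to a torus}
Let $w\in\HH^s_c(U'_\emptyset,\ZZ)$ be the product of the images of $1$ under the connecting maps $\HH^0(\{0\})\to\HH^1_c(\CC^{N'}\setminus\{0\})$, where $N'$ is the size of $T'$. By construction $b_\emptyset=w_1\cdots w_s$ is the image of the pullback of $w$. Over $U'_\emptyset$ we have $\mathcal{C}=\RR^{2r}\rho_*\ZZ$. Hence $\cl(h^rb_\emptyset)$ is the image of
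$$y=f^*w\cdot h^r\in\HH^s_c(f^{-1}U'_\emptyset,\RR^{2r}\rho_*\ZZ)=\HH^s_c(U'_\emptyset,K).$$

Consider the exact sequence
$$\HH^{s-1}_c(T'\setminus U'_\emptyset,K\otimes\ZZ/Md)\to\HH^s_c(U'_\emptyset,K\otimes\ZZ/Md)\to\HH^s_c(T',K\otimes\ZZ/Md).$$
By \eqref{congruence}, the class $MLy$ comes from the first group. By Proposition \ref{key}(2), it vanishes on some slice $T''\subset T'$ of size $1$. On this slice $U''_\emptyset\cong\mathbb{G}_m^s$, and $w$ generates $\HH^s_c(U''_\emptyset,\ZZ)\cong\ZZ$.

\subsection{Applying Artin's theorem}
Since $\rho$ is flat, evaluation on the fundamental cycles of its fibers defines a trace map $\RR^{2r}\rho_*\ZZ/Md\to\ZZ/Md$ \cite[XVIII, 2.9]{SGA4}. It sends $h^r$ to $\delta$. We conclude that
$$ML\delta\cdot f^*w=0\qquad\text{in }\HH^s_c(f^{-1}U''_\emptyset,\ZZ/Md).$$
The morphism $f^{-1}U''_\emptyset\to U''_\emptyset$ is proper and surjective. By Lemma \ref{torus}, the class $f^*w$ has order exactly $Md$. Therefore $d$ divides $L\delta$. \qed

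\section{Finishing the proof of Proposition \ref{key}}\label{finish}

\subsection{Some results on general slices}
Let $T'$ be a slice of size $N'=5nN''$, and put $c=sN''$. Then
\begin{equation}\label{gap}
N'-c\geq4n.
\end{equation}
In the next lemma $A$ may be any smooth irreducible variety, for instance a point. The coefficients are $\QQ$ or $\ZZ/M$.

\begin{lemma}\label{replace}
Let $Q\in D^{\geq0}(U'_J\times A)$, and let $T''\subset T'$ be a general slice of size $N''$. After shrinking $A$, there are a complex $\widehat Q\in D^{\geq0}(T'_J\times A)$ and a morphism $Q\to\widehat Q|_{U'_J\times A}$ with the following properties.
\begin{enumerate}
\item The morphism is an isomorphism over $U''_J\times A$.
\item For every $J'\supset J$, the restriction $\widehat Q_{J'}$ of $\widehat Q$ to $T'_{J'}\times A$ lies in $\pD^{\geq\dim(T'_{J'}\times A)-c}$.
\item If $Q$ is admissible, so is $\widehat Q$.
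\end{enumerate}
\end{lemma}
\begin{proof}
Choose a stratification adapted to $Q$, and let $G\subset U'_J\times A$ be the union of the strata of codimension at most $c$. This is an open set. Put $\widehat Q=\RR\gamma_*(Q|_G)$, where $\gamma\colon G\to T'_J\times A$ is the inclusion.

The product of the general linear groups of the factors of $T'$ acts transitively on $U'_J$. The complement of $G$ has codimension greater than $c\geq\dim U''_J$. So for general $T''$, its intersection with $U''_J\times A$ does not dominate $A$. Shrinking $A$ gives (1).

Since $Q\in D^{\geq0}$, we have $i_\sigma^!Q\in D^{\geq0}$ for every stratum $\sigma$. Hence $Q|_G\in\pD^{\geq\dim G-c}$, and (2) follows from (P1) and (P2). Part (3) follows from Lemma \ref{admissible}.
\end{proof}

Write $\iota_J\colon U'_J\times A\to T'\times A$ for the inclusion. On $T'_J\times A$, the sheaf $\iota_{J!}\ZZ$ is quasi-isomorphic to $\bigotimes_{j\notin J}[\ZZ\to\ZZ_{\{t_j=0\}}]$. Tensoring with $\widehat Q$, we see that
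\begin{equation}\label{koszul}
\iota_{J!}\iota_J^*\widehat Q\ \text{ is an iterated extension of the }\ \widehat Q_{J'}[-|J'\setminus J|],\quad J'\supset J.
\end{equation}

\begin{lemma}\label{compact}
Let $Q\in D^{\geq0}(U'_J)$, and let $T''\subset T'$ be a general slice of size $N''$. The restriction $\HH^i_c(U'_J,Q)\to\HH^i_c(U''_J,Q)$ is zero for $i<s-|J|$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{replace} with $A$ a point. The restriction factors through $\HH^i_c(U'_J,\widehat Q)$. By \eqref{koszul}, it suffices to show that
$$\HH_c^{i-|J'\setminus J|}(T'_{J'},\widehat Q_{J'})=0\qquad\text{for all }J'\supset J.$$
For $J'=I$ the degree is negative, and $\widehat Q_I\in D^{\geq0}$. For $J'\neq I$, the variety $T'_{J'}$ is affine of dimension at least $N'$. By Lemma \ref{replace}(2), \eqref{gap} and (P3), the cohomology then vanishes in degrees less than $4n$.
\end{proof}

\subsection{The key vanishing}
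We return to the parameter space $A$ of the degeneration.

\begin{lemma}\label{hom}
For all $J_1,J_2\subset I$, every morphism
$$\iota_{J_1!}V_{J_1}[-|J_1|]\to\iota_{J_2!}(K_{J_2}\otimes\QQ)[-|J_2|-2r]$$
on $T'\times A$ restricts to zero after one step.
\end{lemma}
\begin{proof}
Apply Lemma \ref{replace} to $Q=K_{J_2}\otimes\QQ$. By part (1) of that lemma, we may replace $Q$ by $\iota_{J_2}^*\widehat Q$. By \eqref{koszul} and adjunction, it then suffices to show that for every $J\supset J_2$ the group
$$\Hom\big(V_{J_1},\ \iota_{J_1}^!\widehat Q_J\,[\,|J_1|-|J|-2r\,]\big)$$
vanishes after shrinking $A$. There are three cases.

If $J\not\subset J_1$, then $U'_{J_1}$ is disjoint from $T'_J$, so $\iota_{J_1}^!\widehat Q_J=0$.

If $J=J_1$, then $\iota_{J_1}^!\widehat Q_J$ is the restriction of $\widehat Q$ to $U'_J\times A$, which is admissible. The map $\varphi_J$ is smooth on $U'_J\times A$. Moreover $2r\geq2$, and
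$$d-|J|\geq3(n-|J|)+2sN\geq3(n-|J|)+2\dim U'_J.$$
So the group vanishes by Corollary \ref{nori-cor}.

If $J\subsetneq J_1$, then $U'_{J_1}$ has codimension at least $N'$ in $T'_J$. By Lemma \ref{replace}(2), (P1) and \eqref{gap}, we have $\iota_{J_1}^!\widehat Q_J\in D^{\geq4n}$. After the shift this complex lies in $D^{\geq3n+2}$. Since $V_{J_1}\in D^{\leq2n+2}$, the group vanishes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Consider systems of groups attached to slices and to open subsets of $A$, equipped with restriction maps. Say that a system \emph{dies in $k$ steps} if each of its elements restricts to zero after $k$ steps. In an exact sequence of systems $\mathcal{M}'\to\mathcal{M}\to\mathcal{M}''$, if the outer terms die in $k'$ and $k''$ steps, then $\mathcal{M}$ dies in $k'+k''$ steps. A finite direct sum of systems dying in one step dies in one step, since the subslice is general.

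(1) Stratify $\widetilde T\times A$ by the number of indices $j$ with $t_j=0$. This expresses each of $\mathcal{V}$ and $\RR\tilde f_*\mathcal{C}_\QQ$ as an iterated extension of $s+1$ complexes, each extended by zero from a stratum. By \eqref{Vface}, the pieces of $\mathcal{V}$ are sums of the complexes $\beta^*\iota_{J!}V_J[-|J|]$.

By adjunction for $\beta$ and proper base change, the morphisms from a piece of $\mathcal{V}$ to a piece of $\RR\tilde f_*\mathcal{C}_\QQ[-2r]$ form a direct sum of the groups in Lemma \ref{hom}. This identification is compatible with restriction to slices. Each of these $(s+1)^2$ systems dies in one step. Hence $\Hom(\mathcal{V},\RR\tilde f_*\mathcal{C}_\QQ[-2r])$ dies in $(s+1)^2$ steps.

(2) The same stratification builds the system in question from the $s$ systems
$$\bigoplus_{|J|=k}\HH_c^{s-1-k}(U'_J\times\{a\},K_J\otimes\ZZ/M),\qquad1\leq k\leq s.$$
Each of them dies in one step by Lemma \ref{compact}.
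\end{proof}

\subsection{Relation with \cite{Pau}}
Koll\'ar's method \cite{Kol} specializes $X$ to a generic projection of a polarized variety on which all curves have divisible degree. Paulsen combines such examples, including the abelian varieties of \cite{DHS}. He proves the conjecture when $d$ is prime to $n!$ and the largest prime power $q$ dividing $d$ satisfies
$$\textstyle\big(\binom n2-1\big)q^n+\big(n!-\binom n2\big)q^{n-1}+(2^n+1)\,n!\leq d,$$
see \cite[Proposition 7]{Pau}. Corollary \ref{cor}(1) removes the condition on $q$ for $d\geq d_0(n)$. Corollary \ref{cor}(2) settles, for large primes, the case of prime degree recorded as open in \cite[\S5]{Pau}. On the other hand, \cite{Pau} reaches degrees far below $d_0(n)$, such as $d=5005$ for $n=3$, and gives examples over $\QQ$. Our argument does neither.

For large $d$, the inequality $\deg Z\geq d$ was already known; see \cite{CCZ} and the references there. Degenerations to reducible hypersurfaces are used in \cite{GH,CCZ}. Degenerations with several parameters are used in \cite{EGFS} to disprove the integral Hodge conjecture for abelian varieties, through a different obstruction.

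\end{document}
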